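\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IW}{{\mathbb W}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\PPPP}{{\mathfrak P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem*{mta}{Theorem A}
\newtheorem*{mtb}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
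\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Control and unique ergodicity for a nonlinear wave equation with a heat bath acting on finitely many modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic Klein--Gordon equation on the circle in contact with a heat bath. Both the noise and the friction reach the field only through finitely many trigonometric polynomials, and two of them are enough. We prove that the Gibbs measure is mixing, and that it is the only stationary measure under which a H\"older norm of exponent greater than~$1/3$ has a finite moment of order~$16$. It follows that the time-averaged moments of the energy cannot all stay bounded for any finite-energy solution. The proof combines a controllability property, a coupling obtained by treating the control as a shift of the noise, an entropy balance for noisy observations of the field, and an integration by parts characterisation of the Gibbs measure.
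\end{abstract}

\tableofcontents

\section{Introduction}
\label{s1}
This paper makes two points. Controllability can force the uniqueness of a stationary measure for an infinite-dimensional Hamiltonian system in which the friction, and not only the noise, has finite rank; and the cubic wave equation is controllable in the required sense. We work throughout with the following model on the circle $\T=\R/2\pi\mathbb Z$, introduced by Rey-Bellet and Thomas~\cite{RT}:
\begin{align}
\dot u&=p,\qquad \dot p=\p_x^2u-u-f(u)-r\cdot\sigma(x),\label{1.1}\\
\dot r&=-r+\la\sigma,p\ra+\sqrt{2T}\,\dot\omega(t).\label{1.2}
\end{align}
Here $u(t,x)$ is a real field, $f$ is a real cubic polynomial with positive leading coefficient, and $r(t)\in\R^m$ represents a heat bath at temperature $T>0$. The components of $\sigma=(\sigma_1,\dots,\sigma_m)$ are real trigonometric polynomials, and $\la\cdot,\cdot\ra$ is the scalar product of $L^2(\T)$. The path~$\omega$ is either a control or a standard Brownian motion in~$\R^m$. The energy of a state $z=(u,p,r)$ is
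\begin{equation}\label{1.3}
H(z)=\frac12\int_\T\bigl(p^2+u_x^2+u^2\bigr)dx+\frac{|r|^2}2+U(u),
\qquad U(u)=\int_\T F(u)\,dx,
\end{equation}
where $F'=f$. It is finite on the space $\EE=H^1\times L^2\times\R^m$. Thermal fields have infinite energy, so we take as the phase space the larger space~$\XX$ of states for which $u$ and a primitive of~$p$ are continuous. Only one hypothesis is imposed on the coupling.

\begin{description}
\item[\sl Saturation.]
The odd polynomials in $\sigma_1,\dots,\sigma_m$ are dense in $C^2(\T)$.
\end{description}

\noindent
It holds for $\sigma=(1,\cos x,\sin x)$ and for $\sigma=(2+\cos x,\sin x)$. Our first result is deterministic and follows from Theorem~\ref{t3.1}. It describes the perturbations of an initial state that can be cancelled by a control.

\begin{mta}
Assume that the saturation hypothesis holds. Given $z\in\XX$, a time $t>0$, a continuous path~$\omega$, and a $C^1$ path~$\eta$, let~$z^\e$ be the initial state that, when driven by $\omega+\e\eta$, arrives at time~$t$ at the same point as~$z$ driven by~$\omega$. Then $\e^{-1}(z^\e-z)$ has a limit in~$\EE$ as $\e\to0$. For every fixed~$z$, the limits obtained for all $t,\omega,\eta$ span a dense subspace of~$\EE$.
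\end{mta}

Let now $\omega$ be a Brownian motion, so that \eqref{1.1}, \eqref{1.2} defines a Markov process in~$\XX$. It preserves the Gibbs measure~$\mu$, formally proportional to $e^{-H(z)/T}dz$. We compare~$\mu$ with the measures that have the following property.

\begin{description}
\item[\sl Regularity.]
For some $\alpha>1/3$, the vector~$r$ and the $C^\alpha$ norms of~$u$ and of the primitive of~$p$ have finite moments of order~$16$.
\end{description}

\noindent
This condition involves no absolute continuity and no finiteness of entropy. It is satisfied by the Gibbs measures at all temperatures, which are mutually singular, and by every measure with bounded support in~$\EE$.

\begin{mtb}
Assume that the saturation hypothesis holds. Then~$\mu$ is the only regular stationary measure of~\eqref{1.1}, \eqref{1.2}, and it is mixing. Furthermore, every solution with an initial state in~$\EE$ satisfies
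\begin{equation}\label{1.4}
\frac1t\int_0^t\E\,H(z(s))^8\,ds\to\infty\quad\mbox{as $t\to\infty$}.
\end{equation}
\end{mtb}

Thus a regular steady state must have all its modes at the temperature of the bath, however high their frequency and however weak the nonlinearity. This is a form of the ultraviolet catastrophe for a classical field. For a linear equation all three conclusions are false.

Return to equilibrium is well understood when the system attached to the bath has finitely many degrees of freedom; see~\cite{JP,EPR}. For Hamiltonian PDEs, ergodicity has been in question since their Gibbs measures were constructed~\cite{LRS,MV}. Rey-Bellet and Thomas~\cite{RT} proved global existence and the invariance of~$\mu$ for \eqref{1.1}, \eqref{1.2} with a pure cubic term. To our knowledge, the uniqueness of a stationary measure, and even the ergodicity of~$\mu$, have remained open for this model and for the other nonlinear Hamiltonian PDEs with a heat bath of finite rank. Relaxation to the Gibbs measure is known for Galerkin truncations~\cite{LMW} and when friction and noise act on every mode; see~\cite{CFL} for the Schr\"odinger equation and~\cite{To} for the cubic wave equation on the circle. Noises that are degenerate in Fourier space or in physical space are treated in~\cite{HM,Sh,KNS,LWXZZ,LXZ}, among many other papers. In those works the dissipation makes the high modes decay, so that only finitely many directions have to be controlled. No such reduction is available here.

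The idea that we start from is due to Shirikyan~\cite{Sh}: a control that cancels a perturbation of the initial state can be regarded as a shift of the noise, the shift changes little in total variation, and this bounds a transport cost. In~\cite{Sh} the resulting coupling is contracting and is iterated. We have no contraction. We use the coupling only once, between an unknown stationary measure and its small translates, and deduce that no entropy escapes to small scales. The other ideas that we borrow are credited in Section~\ref{s2.2}.

Three questions are left open. We do not exclude stationary measures that are not regular. We prove the convergence to~$\mu$ of time averages for a prescribed initial state only under an a priori bound. Finally, we do not consider baths at different temperatures.

Section~\ref{s2} contains the precise statement of the main result and the plan of its proof. The control problem is solved in Section~\ref{s3}, and the proof is carried out in Section~\ref{s4}. Some standard facts are proved in the appendix.

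\subsection*{Notation}
We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the norms in $L^2(\T)$ and $L^\infty(\T)$, and we set $\Lambda=(1-\p_x^2)^{1/2}$ and $\|u\|_s=\|\Lambda^su\|$.

\smallskip\noindent
$\XX$ is the separable Banach space of triples $(u,p,r)$ with $u\in C(\T)$, $r\in\R^m$, and $p=\bar p+\p_xv$, where $\bar p\in\R$ and $v\in C(\T)$ has zero mean. Its norm is $\|u\|_\infty+|\bar p|+\|v\|_\infty+|r|$. Replacing $\|\cdot\|_\infty$ by the norm of $C^\alpha(\T)$, we obtain a function $|z|_\alpha\in[0,\infty]$ whose sublevel sets are compact in~$\XX$.

\smallskip\noindent
$\ZZ=L^2\times H^{-1}\times\R^m$, so that $\EE\subset\XX\subset\ZZ$. We set $\|z\|_\EE=\infty$ for $z\notin\EE$.

\smallskip\noindent
$\VV$ is the space of triples $h=(a,b,c)$ in which $a,b$ are trigonometric polynomials and $c\in\R^m$.

\smallskip\noindent
$\DD$ is the space of smooth functions of~$r$ and of finitely many Fourier coefficients of~$u$ and~$p$ that are bounded together with all their derivatives.

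\smallskip\noindent
$\Omega_t$ is the space of continuous paths $[0,t]\to\R^m$ issued from zero, and $\IW$ is the Wiener measure on it. The integral of~$\psi$ against a measure~$\nu$ is written~$(\psi,\nu)$.

\smallskip\noindent
We fix an even smooth function $\chi:\R\to[0,1]$ equal to~$1$ on $[-1,1]$ and to~$0$ outside $[-2,2]$. Then $S_j$ is the Fourier multiplier with symbol $\chi(2^{-j}k)$, and $\Delta_j=S_j-S_{j-1}$. Note that $S_{j+1}\Delta_j=\Delta_j$.

\section{Main result and scheme of its proof}
\label{s2}
\subsection{Uniqueness and mixing}
\label{s2.1}
For any $\omega\in\Omega_t$, the map $\varphi_t^\omega:z(0)\mapsto z(t)$ defined by~\eqref{1.1}, \eqref{1.2} is a homeomorphism of~$\XX$; see Proposition~\ref{p5.1}. Taking for~$\omega$ a Brownian motion, we obtain a Feller semigroup $\PPPP_t$ and its dual~$\PPPP_t^*$.

Let $\mu_0$ be the centred Gaussian measure under which $u,p,r$ are independent, with covariances $T\Lambda^{-2}$, $TI$, and~$TI$. The Gibbs measure is the probability measure
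\begin{equation}\label{2.1}
\mu(dz)=\mathrm{const}\cdot e^{-U(u)/T}\mu_0(dz).
\end{equation}
Its density is bounded. Under~$\mu_0$, the field~$u$ and the primitive of~$p$ have the regularity of a Brownian path. Hence $|z|_\alpha$ has all its moments finite under~$\mu$ if $\alpha<1/2$, and $|z|_{1/2}=\infty$ almost surely.

\begin{definition}
A probability measure~$\nu$ on~$\XX$ is {\it regular\/} if $\int|z|_\alpha^{16}\,\nu(dz)<\infty$ for some $\alpha\in(\frac13,\frac12]$.
\end{definition}

Let $\OO$ be the vector span of the products $\sigma_{i_1}\cdots\sigma_{i_n}$ with odd~$n$.

\begin{description}
\item[(H)\ Saturation.] The space $\OO$ is dense in $C^2(\T)$.
\end{description}

\begin{theorem}\label{t2.1}
Under Hypothesis~{\rm(H)}, the following holds for any $T>0$.
\begin{description}
\item[Existence and uniqueness.]
The measure~$\mu$ is stationary, and there is no other regular stationary measure.
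\item[Mixing.]
For any $G,\psi\in L^2(\mu)$, we have $(G\,\PPPP_t\psi,\mu)\to(G,\mu)(\psi,\mu)$ as $t\to\infty$.
\item[Time averages.]
Let $z_0\in\XX$ and $\bar\nu_t=t^{-1}\int_0^t\PPPP_s^*\delta_{z_0}ds$. If $\int|z|_\alpha^{16}\,\bar\nu_t(dz)$ stays bounded as $t\to\infty$ for some $\alpha>1/3$, then $\bar\nu_t\to\mu$ weakly. In any case,
\begin{equation}\label{2.2}
\int_\XX|z|_{1/2}^{16}\,\bar\nu_t(dz)\to\infty\quad\mbox{as $t\to\infty$}.
\end{equation}
\end{description}
\end{theorem}

Since $|z|_{1/2}^2\le C(H(z)+C)$ on~$\EE$, relation~\eqref{2.2} implies~\eqref{1.4}, and Theorem~B follows. We give two examples concerning Hypothesis~(H).

\begin{example}
If $\sigma=(1,\cos x,\sin x)$, then $\OO$ contains all trigonometric polynomials. More generally, let $\sigma:\T\to\R^m$ be an embedding whose image does not meet that of~$-\sigma$. Any smooth function on~$\T$ can then be written as $g\circ\sigma$ with a smooth odd function~$g$, and $g$ can be approximated by odd polynomials in~$C^2_{\rm loc}$. Hence (H) holds. This applies to $\sigma=(2+\cos x,\sin x)$.
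\end{example}

\begin{example}
The hypothesis cannot be dropped. If $f(u)=u^3$ and $\sigma=(\cos x,\sin x)$, then the states with $(u,p)(x+\pi)=-(u,p)(x)$ form an invariant subspace. Its own Gibbs measure is a second regular stationary measure.
\end{example}

\subsection{A criterion for equilibrium and its application}
\label{s2.2}
For $h=(a,b,c)\in\VV$, the formal derivative of the energy along~$h$,
$$
H_h(z)=\la u,\Lambda^2a\ra+\la f(u),a\ra+\la p,b\ra+r\cdot c,
$$
is a continuous function on~$\XX$. We set $D_h\psi=T\p_h\psi-H_h\psi$ and, in particular, $D_i\psi=T\p_{r_i}\psi-r_i\psi$. The generator of the process acts on~$\DD$ as
\begin{equation}\label{2.3}
\LL=\cA+\sum_{i=1}^mD_i\,\p_{r_i},
\end{equation}
where $\cA$ is the derivative along the conservative vector field
$$
X(z)=\bigl(p,\,-\Lambda^2u-f(u)-r\cdot\sigma,\,\la\sigma,p\ra\bigr).
$$
The following criterion says that if the bath variables are Maxwellian and independent of the field, then the field is in equilibrium.

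\begin{proposition}\label{p2.5}
Assume~{\rm(H)}. Let $\{\nu_t,t\in\R\}$ be a weakly continuous family of probability measures such that $\sup_t\int|z|_\alpha^{16}\nu_t(dz)<\infty$ for some $\alpha\in(\frac13,\frac12]$. Suppose that, for all $\psi\in\DD$, $t\in\R$, and $i=1,\dots,m$,
\begin{equation}\label{2.4}
\frac{d}{dt}(\psi,\nu_t)=(\LL\psi,\nu_t),\qquad (D_i\psi,\nu_t)=0.
\end{equation}
Then $\nu_t=\mu$ for all~$t$.
\end{proposition}

The main task is to verify the second relation in~\eqref{2.4} for a regular stationary measure~$\nu$. In finite dimension one argues as follows. The noise creates entropy at the rate~$TI$, where $I$ is the Fisher information of~$\nu$ in the variable~$r$. The friction removes entropy at the rate~$m$, and $X$ preserves it by Liouville's theorem. Hence $TI=m$. The energy balance gives $\E|r|^2=mT$, and the two relations force equality in the Cram\'er--Rao inequality.

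In infinite dimension there is no Liouville measure, and~$\nu$ might be concentrated on a thin set along which the flow contracts. We therefore consider the entropy of an observation of the state with a Gaussian error of size~$\e$. A first, rough estimate of its variation in time gives the following result.

\begin{proposition}\label{p2.6}
Let $\nu$ be a regular stationary measure, let $t>0$, and let $(\omega,z)$ have the law $\IW\otimes\nu$ on $\Omega_t\times\XX$. Then the law of $(\omega,\varphi_t^\omega(z))$ is absolutely continuous with respect to~$\IW\otimes\nu$.
\end{proposition}

This allows us to shift the noise while keeping the final state fixed. The initial state then moves in one of the directions described in Theorem~A, and its law changes little. To express this, for a continuous map $Z:\XX\to\EE$ we introduce the transport cost
\begin{equation}\label{2.5}
\CC_\e(Z)=\inf\E\min\bigl\{1,\|\e^{-1}(z'-z)-Z(z)\|_\EE\bigr\},
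\end{equation}
where the infimum is over all pairs of random variables $z,z'$, each with law~$\nu$. We call $Z$ {\it tangent to~$\nu$\/} if $\CC_\e(Z)\to0$ as $\e\to0^+$.

\begin{proposition}\label{p2.7}
Under Hypothesis~{\rm(H)}, every constant map $Z\equiv h\in\EE$ is tangent to every regular stationary measure.
\end{proposition}

This property replaces the existence of a density. It enables us to pass to the limit $\e\to0$ in the entropy balance with the sharp constant, which gives the last ingredient.

\begin{proposition}\label{p2.8}
Under Hypothesis~{\rm(H)}, every regular stationary measure~$\nu$ satisfies $(D_i\psi,\nu)=0$ for $\psi\in\DD$ and $i=1,\dots,m$.
\end{proposition}

Let us indicate the origin of the tools. The passage from a control to a bound for a transport cost follows~\cite{Sh}. Tangent fields are akin to the decomposability bundle of~\cite{AM}, and saturation by large controls goes back to~\cite{AS}. The finite-dimensional relation between volume contraction, relative entropy, and Fisher information can be found in~\cite{Ba,BBP}. The derivation of the Gibbs property from the absence of entropy production is a classical scheme for infinite particle systems; see, for instance,~\cite{FFL}. Our entropy estimate is a relative of the commutator lemma of~\cite{DL}, written with the help of standard identities for the Gaussian channel~\cite{GSV} and a normal form in the spirit of~\cite{Sha}. The bound for the energy flux, with its exponent~$1/3$, is that of~\cite{CET}.

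\section{Control problem}
\label{s3}
\subsection{Compensation of a perturbation}
Let us write \eqref{1.1}, \eqref{1.2} as
\begin{equation}\label{3.1}
\dot z=Lz-(0,f(u),0)+\sqrt{2T}\,(0,0,\dot\omega),
\end{equation}
where $Lz=(p,-\Lambda^2u-r\cdot\sigma,\la\sigma,p\ra-r)$. The operator~$L$ generates a strongly continuous group both in~$\XX$ and in~$\EE$; see Section~\ref{s5.1}. Let $u(t)$ be the first component of $\varphi_t^\omega(z)$, and let $R_t=R_t(\omega,z)$ be the operator taking $y(0)$ to~$y(t)$ for the linearised equation
\begin{equation}\label{3.2}
\dot y=Ly-\bigl(0,f'(u(t))y_1,0\bigr),\qquad y=(y_1,y_2,y_3).
\end{equation}
The last term is a bounded operator in~$\EE$ of norm at most $C\|f'(u(t))\|_\infty$. Therefore $R_t$ is invertible in~$\EE$. The operators $R_t^{\pm1}$ are strongly continuous in~$t$, and they are norm continuous in $(\omega,z)$, locally uniformly in~$t$.

A {\it field\/} is a continuous map $\XX\to\EE$. A vector space of fields is said to be {\it closed\/} if it contains every field that is the pointwise limit of a sequence of its elements.

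\begin{theorem}\label{t3.1}
For $t>0$, $\omega\in\Omega_t$, and a $C^1$ path $\eta\in\Omega_t$, define the field
\begin{equation}\label{3.3}
Z_{t,\omega,\eta}(z)=-\sqrt{2T}\int_0^tR_s(\omega,z)^{-1}\bigl(0,0,\dot\eta(s)\bigr)\,ds.
\end{equation}
\begin{description}
\item[Compensation.]
For any $z\in\XX$, the state $z^\e=(\varphi_t^{\omega+\e\eta})^{-1}(\varphi_t^\omega(z))$ satisfies
\begin{equation}\label{3.4}
\bigl\|\e^{-1}(z^\e-z)-Z_{t,\omega,\eta}(z)\bigr\|_\EE\to0\quad\mbox{as $\e\to0$}.
\end{equation}
\item[Saturation.]
Under Hypothesis~{\rm(H)}, any closed vector space~$\TT$ of fields that contains all the fields~\eqref{3.3} contains all the constant fields.
\end{description}
\end{theorem}

To derive Theorem~A, fix~$z$ and take for~$\TT$ the space of fields whose value at~$z$ lies in the closed span of the vectors $Z_{t,\omega,\eta}(z)$.

\subsection{Proof of Theorem~\ref{t3.1}}
{\it Step 1: Compensation.}
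The function $y^\e(s)=\e^{-1}(\varphi_s^{\omega+\e\eta}(z^\e)-\varphi_s^\omega(z))$ vanishes at $s=t$. It solves~\eqref{3.2} with the source $\sqrt{2T}(0,0,\dot\eta)$ and with $f'(u)$ replaced by a difference quotient of~$f$. By Proposition~\ref{p5.1}, this quotient converges to~$f'(u)$ uniformly on $[0,t]\times\T$. The linear equation is uniquely solvable both in~$\XX$ and in~$\EE$. Hence $y^\e$ converges in $C([0,t],\EE)$ to the solution of~\eqref{3.2} with the same source that vanishes at time~$t$. By Duhamel's formula, its value at zero is~\eqref{3.3}.

\smallskip
{\it Step 2: Differentiation in time.}
Let $E$ be the set of vectors $h\in\EE$ such that the field $z\mapsto R_t(\omega,z)^{-1}h$ belongs to~$\TT$ for all $t\ge0$ and all~$\omega$. It is a closed subspace of~$\EE$. Since $R_0=I$, it suffices to show that $E=\EE$.

Letting $\dot\eta$ concentrate at a point in~\eqref{3.3}, we see that $(0,0,c)\in E$ for all $c\in\R^m$. If $h=(a,b,c)\in E\cap\VV$, then the field
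\begin{equation}\label{3.5}
\frac d{dt}R_t^{-1}h=-R_t^{-1}\bigl(Lh-(0,f'(u(t))a,0)\bigr)
\end{equation}
belongs to~$\TT$, being a pointwise limit of difference quotients. When $a=0$, this means that $Lh\in E$. Now $L(0,0,c)=(0,-c\cdot\sigma,-c)$ and $L(0,b,0)=(b,0,\la\sigma,b\ra)$. Let $E_0$ be the space of trigonometric polynomials~$a$ such that $(0,a,0)\in E$. We have shown that $E_0$ contains $\sigma_1,\dots,\sigma_m$ and that $(a,0,0)\in E$ for $a\in E_0$. One more application of~\eqref{3.5} gives
\begin{equation}\label{3.6}
R_t^{-1}\bigl(0,\Lambda^2a+f'(u(t))a,0\bigr)\in\TT\quad\mbox{for $a\in E_0$ and all $t,\omega$}.
\end{equation}

\smallskip
{\it Step 3: A large control on a short interval.}
Fix $t$, $\omega\in\Omega_t$, and $c\in\R^m$. For $\delta>0$, extend~$\omega$ to $[0,t+\delta]$ by requiring that $\sqrt{2T}\,\dot\omega=-6\delta^{-3}c$ on $(t,t+\delta)$. This extension does not depend on~$z$. The vector $(0,0,c)$ lies in a finite-dimensional subspace invariant under~$L$, and the first component of $e^{sL}(0,0,c)$ is $-\frac12s^2c\cdot\sigma+O(s^3)$. Denoting the first component by~$[\,\cdot\,]_1$, we obtain from Duhamel's formula, for $0\le s\le\delta$,
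\begin{multline*}
u(t+s)=[e^{sL}z(t)]_1+(s/\delta)^3c\cdot\sigma+O(\delta)\\
-\int_0^s\bigl[e^{(s-s')L}(0,f(u(t+s')),0)\bigr]_1ds'.
\end{multline*}
This is a closed equation for~$u$ in~$C(\T)$. For each fixed~$z$, it shows that $u$ stays bounded on $[t,t+\delta]$ as $\delta\to0$ and that $u(t+\delta)\to u(t)+c\cdot\sigma$ uniformly. Equation~\eqref{3.2} involves only~$u$, so $R_{t+\delta}^{-1}\to R_t^{-1}$ strongly. Writing~\eqref{3.6} at time $t+\delta$ and passing to the limit, we get
$$
R_t^{-1}\bigl(0,\Lambda^2a+f'(u(t)+c\cdot\sigma)a,0\bigr)\in\TT.
$$

\smallskip
{\it Step 4: Conclusion.}
The last expression is a quadratic polynomial in~$c$, so its coefficients belong to~$\TT$. Since $f'''$ is a non-zero constant, the quadratic terms show that $\sigma_i\sigma_ja\in E_0$ whenever $a\in E_0$. Thus $E_0\supset\OO$, and $E\supset\OO\times\OO\times\R^m$. By~(H), the latter space is dense in~$\EE$. \qed

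\section{Proof of Theorem~\ref{t2.1}}
\label{s4}
We first construct a finite-dimensional observable for which the flow is nearly an isometry and estimate the variation of its entropy. Propositions~\ref{p2.6}, \ref{p2.7}, and~\ref{p2.8} are then proved in this order. The criterion is established in Section~\ref{s4.6}, and the theorem is derived in Section~\ref{s4.7}.

We fix $\alpha\in(\frac13,\frac12]$ and set $\kappa=\alpha-\frac13$ and $M(z)=1+|z|_\alpha$. We shall use the elementary inequalities
\begin{equation}\label{4.1}
\|u-S_ju\|_\infty+\|p-S_jp\|_{-1}\le C2^{-j\alpha}M(z),\qquad
\|S_jp\|_\infty\le C2^{j(1-\alpha)}M(z).
\end{equation}
In Sections~\ref{s4.1}--\ref{s4.5}, constants denoted by~$C$ depend only on $f,\sigma,T,\alpha$, and those denoted by~$C_J$ may also depend on the integer~$J$ introduced below. Neither depends on~$\e$.

\subsection{An almost isometric observable}
\label{s4.1}
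Set $Q=\Lambda^{-2/3}$ and endow~$\VV$ with the scalar product
$$
(z,z')_*=\la Q\Lambda^2u,u'\ra+\la Qp,p'\ra+r\cdot r'
$$
and the corresponding norm~$|\cdot|_*$. The truncated nonlinearities $f_j(y)=\chi(2^{-j/2}y)f(y)$ satisfy
\begin{equation}\label{4.2}
\begin{gathered}
|f_j'(y)|\le C\min\{2^j,1+y^2\},\qquad |f_j''(y)|\le C(1+|y|),\\
|f_j'(y)-f'(y)|\le C2^{-j/2}(1+|y|)^3.
\end{gathered}
\end{equation}
Given an integer~$J$ and $\e\in(0,1)$, let $K$ be the least integer greater than~$J$ such that $2^{-K\alpha}\le\e$. Define
\begin{equation}\label{4.3}
\Theta(z)=\bigl(S_Ku+N(u),\,S_Kp,\,r\bigr),\qquad
N(u)=\frac12\Lambda^{-2}\sum_{j=J+1}^K\Delta_jf_j(S_{j+1}u).
\end{equation}
The map~$\Theta$ takes values in the Euclidean space $\VV_K\subset\VV$ of triples of degree at most~$2^{K+1}$. The first inequality in~\eqref{4.2} gives
\begin{equation}\label{4.4}
\|N(u)-N(u')\|\le C2^{-J}\|u-u'\|,\qquad |\Theta(z)-\Theta(z')|_*\le C\|z-z'\|_\EE.
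\end{equation}
We always take $J\ge J_0$, where $J_0$ is so large that $S_{J_0}\sigma=\sigma$ and the factor $C2^{-J_0}$ in~\eqref{4.4} is at most~$\frac12$. Along any solution we have
\begin{equation}\label{4.5}
\Theta(z(t))=\Theta(z(0))+\int_0^tB(z(s))\,ds+\sqrt{2T}\,(0,0,\omega(t)),
\end{equation}
where
$$
B(z)=\bigl(S_Kp+N'(u)p,\ -\Lambda^2S_Ku-S_Kf(u)-r\cdot\sigma,\ \la\sigma,p\ra-r\bigr).
$$
The purpose of the correction~$N$ is to make the remainder in the next lemma quadratic in the weak norm~$\|\cdot\|_\ZZ$.

\begin{lemma}\label{l4.1}
Let $z,z'\in\XX$ be such that $M=M(z)+M(z')<\infty$, and write $z-z'=(w,q,c)$. Then
\begin{multline}\label{4.6}
\bigl(B(z)-B(z'),\Theta(z)-\Theta(z')\bigr)_*\\
=-\la Qq,S_J(f(u)-f(u'))\ra+c\cdot\la(I-Q)\sigma,q\ra-|c|^2+\mathcal R,
\end{multline}
where $|\mathcal R|\le C2^{-\kappa J}M^4\|z-z'\|_\ZZ^2$.
\end{lemma}

\begin{proof}
Let $d=\|z-z'\|_\ZZ$, $w_j=S_{j+1}w$, and $q_j=S_{j+1}q$, so that $\|w_j\|\le d$ and $\|q_j\|\le C2^jd$. With $u^\tau=u'+\tau w$ and $p^\tau=p'+\tau q$, set
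\begin{gather*}
V=\int_0^1f'(u^\tau)\,d\tau,\qquad V_j=\int_0^1f_j'(S_{j+1}u^\tau)\,d\tau,\\
W_j=\int_0^1f_j''(S_{j+1}u^\tau)\,S_{j+1}p^\tau\,d\tau.
\end{gather*}
By \eqref{4.1}, \eqref{4.2}, and the inequality $\alpha\le\frac12$,
\begin{equation}\label{4.7}
\begin{gathered}
\|V\|_{C^\alpha}+\|V_j\|_{C^\alpha}\le CM^2,\qquad \|V_j-V\|_\infty\le C2^{-j\alpha}M^3,\\
\|W_j\|_\infty\le C2^{j(1-\alpha)}M^2.
\end{gathered}
\end{equation}
All sums below are over $J<j\le K$. We have $f(u)-f(u')=Vw$, $N(u)-N(u')=\Lambda^{-2}n_0$, and $N'(u)p-N'(u')p'=\Lambda^{-2}n_1$, where
$$
n_0=\frac12\sum\Delta_j(V_jw_j),\qquad n_1=\frac12\sum\Delta_j(V_jq_j+W_jw_j).
$$
On the left-hand side of~\eqref{4.6}, the two terms $\pm\la Q\Lambda^2S_Kq,S_Kw\ra$ cancel. The terms containing~$c$ are those displayed in~\eqref{4.6}. What is left equals
$$
\la QS_Kq,n_0\ra+\la QS_Kw,n_1\ra-\la QS_K^2q,Vw\ra+\la Q\Lambda^{-2}n_1,n_0\ra.
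$$
Set $Q_j=QS_K\Delta_j$, so that $QS_K^2=QS_J+\sum Q_j$ and $Q_jS_{j+1}=Q_j$. Then $\mathcal R=\sum\mathcal R_j+\la Q\Lambda^{-2}n_1,n_0\ra$, where
\begin{align*}
\mathcal R_j&=\tfrac12\la Q_jq,V_jw_j\ra+\tfrac12\la Q_jw,V_jq_j+W_jw_j\ra-\la Q_jq,Vw\ra\\
&=\tfrac12\la[V_j,Q_j]w_j,q_j\ra+\tfrac12\la Q_jw,W_jw_j\ra\\
&\qquad+\la Q_jq_j,(V_j-V)w_j\ra+\la q_j,[V,Q_j](w-w_j)\ra.
\end{align*}
The operator~$Q_j$ is a convolution with a kernel~$k_j$ such that $\int|x|^\theta|k_j(x)|\,dx\le C2^{-j(2/3+\theta)}$ for $0\le\theta\le1$, uniformly in $K\ge j$. Hence its norm in~$L^2$ is at most $C2^{-2j/3}$, and the norms of the two commutators are at most $C2^{-j(2/3+\alpha)}M^2$. In view of~\eqref{4.7}, each of the four terms is bounded by $C2^{j(1/3-\alpha)}M^3d^2$. Their sum over $j>J$ is bounded by $C2^{-\kappa J}M^3d^2$. Finally,
$$
|\la Q\Lambda^{-2}n_1,n_0\ra|\le\|n_1\|_{-4/3}\|n_0\|_{-4/3}\le C\,2^{-J/3}M^2d\cdot2^{-4J/3}M^2d.
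$$
This proves the lemma.
\end{proof}

\subsection{Observation with a Gaussian error}
\label{s4.2}
Let $z$ be an arbitrary random variable in~$\XX$ such that $\E M(z)^6<\infty$, and let $\xi$ be an independent standard Gaussian vector in the Euclidean space~$\VV_K$. Set
\begin{equation}\label{4.8}
Y=\Theta(z)+\e\xi,\qquad \rho=\e^{-1}\E(\xi\,|\,Y).
\end{equation}
If $g$ is the density of~$Y$, then $\rho=-\nabla\log g(Y)$. We write $\rho_1,\dots,\rho_m$ for the coordinates of the third component of~$\rho$. Let $\{e_k\}$ be an $L^2$-orthonormal basis of the space of trigonometric polynomials of degree at most~$2^{J+1}$, and let $h_k=(0,e_k,0)$. Define
$$
\gamma_\e=\e\sum_{i=1}^m(\E\rho_i^2)^{1/2}+\e\sum_k\bigl(\E(\rho,h_k)_*^2\bigr)^{1/2}.
$$
Since conditional expectation is a contraction, we always have $\gamma_\e\le C_J$.

\begin{lemma}\label{l4.2}
In the above notation,
\begin{equation}\label{4.9}
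\bigl|\E(B(z),\rho)_*+m\bigr|\le\bigl(C2^{-\kappa J}+C_J\gamma_\e\bigr)\,\E M(z)^6.
\end{equation}
\end{lemma}

\begin{proof}
Let $(z',\xi')$ be a conditionally independent copy of $(z,\xi)$ given~$Y$. It has the same law as $(z,\xi)$, and $\Theta(z)-\Theta(z')=\e(\xi'-\xi)$. Let $M=M(z)+M(z')$. By \eqref{4.1}, \eqref{4.4}, and the choice of~$K$,
\begin{equation}\label{4.10}
\|z-z'\|_\ZZ\le C\e\bigl(\|\xi\|_\ZZ+\|\xi'\|_\ZZ+M\bigr).
\end{equation}
All moments of $\|\xi\|_\ZZ$ are bounded uniformly in~$K$, because $\sum_{k\in\mathbb Z}(1+k^2)^{-2/3}<\infty$. So the remainder in~\eqref{4.6} satisfies $\e^{-2}\E|\mathcal R|\le C2^{-\kappa J}\E M(z)^6$.

We have $\Theta(z)-\E(\Theta(z)|Y)=\e^2\rho-\e\xi$, and $\xi$ is centred and independent of~$z$. Hence, for any square integrable $\Phi(z)$ and any $h\in\VV_K$,
\begin{equation}\label{4.11}
\E\,\Phi(z)(\rho,h)_*=\frac1{2\e^2}\,\E\bigl(\Phi(z)-\Phi(z')\bigr)\bigl(\Theta(z)-\Theta(z'),h\bigr)_*.
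\end{equation}
We apply this to the coordinates of~$B$, use Lemma~\ref{l4.1}, and apply~\eqref{4.11} in the opposite direction to the three explicit terms. With $\Phi_k(u)=\la f(u),S_Je_k\ra$ and $\ell_i(p)=\la(I-Q)\sigma_i,p\ra$, this gives
$$
\E(B(z),\rho)_*=-\sum_k\E\,\Phi_k(u)(\rho,h_k)_*+\sum_i\E\,\ell_i(p)\rho_i-\sum_i\E\,r_i\rho_i+\frac{\E\mathcal R}{2\e^2}.
$$
Let $Y^u,Y^p,Y^r$ and $\xi^u,\xi^p,\xi^r$ be the components of~$Y$ and~$\xi$. We treat the three sums in turn.

Since $\xi^p$ is independent of~$Y^u$, the variable $(\rho,h_k)_*$ is orthogonal to all functions of~$Y^u$. We may therefore replace $\Phi_k(u)$ by $\Phi_k(u)-\E(\Phi_k(u)|Y^u)$. If $(z'',\xi'')$ is a conditionally independent copy of $(z,\xi)$ given~$Y^u$ alone, then the bound~\eqref{4.10} still holds for $\|u-u''\|$. Moreover, $|\Phi_k(u)-\Phi_k(u'')|\le C(M(z)+M(z''))^2\|u-u''\|$. Consequently,
$$
\E\bigl|\Phi_k(u)-\E(\Phi_k(u)|Y^u)\bigr|^2=\tfrac12\E|\Phi_k(u)-\Phi_k(u'')|^2\le C\e^2\,\E M(z)^6,
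$$
and the first sum is at most $C\gamma_\e\,\E M(z)^6$ in absolute value.

Similarly, $\ell_i(p)=\ell_i(Y^p)-\e\ell_i(\xi^p)$, and $\rho_i$ is orthogonal to all functions of~$Y^p$. So the second sum is at most $C\gamma_\e$ in absolute value. Finally, $r_i=Y_i^r-\e\xi_i^r$, whence
\begin{equation}\label{4.12}
\E\,r_i\rho_i=1-\e^2\,\E\rho_i^2.
\end{equation}
Since $\e^2\E\rho_i^2\le1$, the third sum differs from~$m$ by at most~$\gamma_\e$.
\end{proof}

\subsection{Proof of Proposition~\ref{p2.6}}
\label{s4.3}
Take $J=J_0$, and set $z(s)=\varphi_s^\omega(z)$ and $Y_s=\Theta(z(s))+\e\xi$, where $\xi$ is independent of~$(\omega,z)$. Denote by $\cS(Y_s)$ the differential entropy of~$Y_s$ and by $\cS(Y_s|\omega)$ that of its conditional law given~$\omega$. By stationarity, $\int_0^t\E(M(z(s))^{16}|\omega)\,ds<\infty$ almost surely. Translations do not change the entropy. Hence, for a fixed~$\omega$, we can discard the last term in~\eqref{4.5} and apply Proposition~\ref{p5.5} with $\Sigma=0$. Using Lemma~\ref{l4.2} for the conditional law of~$z(s)$, together with the bound $\gamma_\e\le C_J$, we obtain
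$$
\cS(Y_t|\omega)\ge\cS(Y_0)-C\int_0^t\E\bigl(M(z(s))^6\,|\,\omega\bigr)\,ds.
$$
Stationarity also gives $\cS(Y_t)=\cS(Y_0)$. So the mutual information of~$\omega$ and~$Y_t$ satisfies
$$
I(\omega;Y_t)=\cS(Y_t)-\E\,\cS(Y_t|\omega)\le Ct\,(M^6,\nu).
$$
As $\e\to0$, the variable $Y_t$ converges in probability in~$\ZZ$ to $\Theta_\infty(z(t))$, where $\Theta_\infty$ is defined by~\eqref{4.3} with $K=\infty$. Relative entropy is jointly lower semicontinuous under weak convergence, so $I(\omega;\Theta_\infty(z(t)))<\infty$. The map $\Theta_\infty:\XX\to\ZZ$ is continuous, and it is injective by~\eqref{4.4}. It therefore has a Borel left inverse, and $I(\omega;z(t))<\infty$. This number is the relative entropy of the law of $(\omega,z(t))$ with respect to $\IW\otimes\nu$, and the absolute continuity follows. \qed

\subsection{Proof of Proposition~\ref{p2.7}}
\label{s4.4}
By Proposition~\ref{p5.3}, the fields tangent to~$\nu$ form a closed vector space. In view of Theorem~\ref{t3.1}, it suffices to prove that each field $Z_{t,\omega_0,\eta}$ is tangent.

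Let $\Gamma\subset\Omega_t$ be an open ball centred at~$\omega_0$; then $\IW(\Gamma)>0$. Let $(\omega,z)$ have the law $\IW(\,\cdot\,|\Gamma)\otimes\nu$, and set $y=\varphi_t^\omega(z)$. By Proposition~\ref{p2.6}, the law of $(\omega,y)$ is absolutely continuous with respect to $\IW\otimes\nu$. By Proposition~\ref{p5.4}, the law of $(\omega+\e\eta,y)$ converges to it in total variation as $\e\to0$. The map $(\omega,y)\mapsto(\varphi_t^\omega)^{-1}(y)$ takes these two pairs to~$z$ and to the state~$z^\e$ of Theorem~\ref{t3.1}, respectively. Hence the law of~$z^\e$ converges to~$\nu$ in total variation.

Using a maximal coupling, we find on an extension of the probability space a variable~$z'$ with law~$\nu$ such that $\IP\{z'\ne z^\e\}\to0$. We substitute the pair $(z,z')$ into~\eqref{2.5} and use~\eqref{3.4}:
$$
\limsup_{\e\to0}\CC_\e(Z_{t,\omega_0,\eta})\le\E\min\bigl\{1,\|Z_{t,\omega,\eta}(z)-Z_{t,\omega_0,\eta}(z)\|_\EE\bigr\}.
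$$
Since $Z_{t,\omega,\eta}(z)$ is continuous in~$\omega$, the right-hand side tends to zero with the radius of~$\Gamma$. \qed

\subsection{Proof of Proposition~\ref{p2.8}}
\label{s4.5}
We use the notation of Section~\ref{s4.2} for a variable~$z$ with law~$\nu$.

\smallskip
{\it Step 1: For each fixed~$J$, we have $\gamma_\e\to0$ as $\e\to0$.}
Let $h$ be one of the vectors~$h_k$ or a non-zero vector $(0,0,c)$, and let $\lambda\ne0$ be a real number. Then $\Theta(z+\e\lambda h)=\Theta(z)+\e\lambda h$. The total variation distance between the laws of $y+\e\xi$ and $y'+\e\xi$ is at most $\min\{1,\e^{-1}|y-y'|_*\}$. By~\eqref{4.4}, the distance between the laws of $Y+\e\lambda h$ and~$Y$ is therefore at most $C\,\CC_\e(\lambda h)$, which tends to zero by Proposition~\ref{p2.7}.

The density of the first of these laws with respect to the second, evaluated at~$Y$, thus tends to~$1$ in probability. By Jensen's inequality, this density satisfies
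$$
\E\Bigl(e^{\lambda(\xi,h)_*-\lambda^2|h|_*^2/2}\,\Big|\,Y\Bigr)\ge e^{\lambda\e(\rho,h)_*-\lambda^2|h|_*^2/2}.
$$
Hence $\IP\{\lambda\e(\rho,h)_*>\lambda^2|h|_*^2\}\to0$. Taking $\lambda$ small and of either sign, we see that $\e(\rho,h)_*\to0$ in probability. These variables are bounded in~$L^4$, so they tend to zero in~$L^2$.

\smallskip
{\it Step 2: Entropy balance.}
We apply Proposition~\ref{p5.5} to the process~\eqref{4.5}, where $z(t)$ is the stationary solution. The entropy does not depend on time, so $T\sum_i\E\rho_i^2=-\E(B(z),\rho)_*$. Lemma~\ref{l4.2} and Step~1 give
\begin{equation}\label{4.13}
\limsup_{\e\to0}\,T\sum_{i=1}^m\E\rho_i^2\le m+C2^{-\kappa J}(M^6,\nu).
\end{equation}

\smallskip
{\it Step 3: Energy balance.}
For $j\ge J_0$, It\^o's formula for $H(S_ju,S_jp,r)$ and stationarity imply that
$$
\E|r|^2-mT=\E\la f(S_ju)-S_jf(u),S_jp\ra.
$$
Write $S_jf(u)(x)$ as a convolution and expand~$f$ around the value $S_ju(x)$. The linear term integrates to zero, so $\|f(S_ju)-S_jf(u)\|_\infty\le C2^{-2j\alpha}M(z)^3$. By~\eqref{4.1}, the right-hand side above is $O(2^{j(1-3\alpha)})$. Letting $j\to\infty$, we obtain $\E|r|^2=mT$.

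\smallskip
{\it Step 4: Conclusion.}
Expanding the square and using \eqref{4.12}, \eqref{4.13}, and Step~3, we find that
\begin{equation}\label{4.14}
\limsup_{\e\to0}\sum_{i=1}^m\E(T\rho_i-r_i)^2\le C2^{-\kappa J}(M^6,\nu).
\end{equation}
Let $\psi\in\DD$, and let $J$ be so large that $\psi$ involves only the frequencies $|k|\le2^J$. Then $\psi(\Theta(z))=\psi(z)$, so that $\psi(Y)\to\psi(z)$ in probability as $\e\to0$, and the same is true for~$\p_{r_i}\psi$. Gaussian integration by parts in~$\xi$ gives $\E\,\p_{r_i}\psi(Y)=\E\,\psi(Y)\rho_i$. Combining this with~\eqref{4.14}, we get
$$
|(D_i\psi,\nu)|^2\le C2^{-\kappa J}(M^6,\nu)\sup|\psi|^2.
$$
It remains to let $J\to\infty$. \qed

\subsection{Proof of Proposition~\ref{p2.5}}
\label{s4.6}
Let $\VV_0$ be the vector space of those $h\in\VV$ for which $(D_h\psi,\nu_t)=0$ for all $\psi\in\DD$ and all~$t$. It contains the vectors $(0,0,c)$. For $h\in\VV_0$, the identity extends to any function~$\psi$ on~$\XX$ such that $\psi$ and $\p_h\psi$ are continuous and bounded by a multiple of $(1+\|z\|_\XX)^9$. Indeed, it suffices to replace $(u,p)$ by $(S_ju,S_jp)$, to cut off and mollify in finite dimension, and to use dominated convergence.

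Set $\cA'=\p_t+\cA$. For a function $\Psi(t,z)$, we write $\Psi\equiv0$ if $\int(\Psi(t,\cdot),\nu_t)\,dt=0$. From now on, $\Psi=\theta(t)\psi(z)$ with $\theta\in C_0^\infty(\R)$ and $\psi\in\DD$. Relations~\eqref{2.3} and~\eqref{2.4} imply that $\cA'\Psi\equiv0$. By a cut-off, this remains true if $\psi$ and its first derivatives are allowed to grow like polynomials of degree~$9$. Since $(D_h\psi,\nu_t)$ is continuous in~$t$, a vector~$h$ belongs to~$\VV_0$ as soon as $D_h\Psi\equiv0$ for all~$\Psi$.

\smallskip
{\it Step 1: Linear brackets.}
Let $h=(0,b,c)\in\VV_0$ and $h'=\p_hX=(b,-c\cdot\sigma,\la\sigma,b\ra)$. A direct computation gives $\cA H_h=-H_{h'}$. Hence
$$
D_{h'}\Psi=D_h\cA'\Psi-\cA'D_h\Psi\equiv0,
$$
so that $h'\in\VV_0$. It follows that $(0,\sigma_i,0)\in\VV_0$, and that $(a,0,0)\in\VV_0$ whenever $(0,a,0)\in\VV_0$.

\smallskip
{\it Step 2: Cubic bracket.}
Let $h=(a,0,0)\in\VV_0$. We claim that $(0,a^3,0)\in\VV_0$. The function $\cA H_h$ is not defined on~$\XX$, so we regularise. For large~$j$, set
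$$
G(z)=\la u,\Lambda^2a\ra+\la f(S_ju),a\ra,\qquad \widetilde D=T\p_h-G.
$$
Then
\begin{equation}\label{4.15}
[\widetilde D,\cA']=T\p_{(0,-\Lambda^2a-f'(u)a,0)}+\la p,\Lambda^2a\ra+\la S_jp,f'(S_ju)a\ra.
\end{equation}
Since $G$ does not depend on~$p$, each further commutator with~$\widetilde D$ applies $T\p_h$ to the coefficients in~\eqref{4.15}. After two such operations we obtain, for large~$j$,
\begin{equation}\label{4.16}
\begin{gathered}
-T^2f'''\,D_{(0,a^3,0)}\Psi=\widetilde D\,\Xi-\cA'\widetilde D^3\Psi,\\
\Xi=\bigl(\widetilde D^2\cA'-3\widetilde D\cA'\widetilde D+3\cA'\widetilde D^2\bigr)\Psi.
\end{gathered}
\end{equation}
We have $\cA'\widetilde D^3\Psi\equiv0$ and $D_h\Xi\equiv0$, so it remains to estimate $(\widetilde D-D_h)\Xi=(H_h-G)\Xi$.

The difference $H_h-G$ is the scalar product of $u-S_ju$ with a function~$v$ whose $C^\alpha$ norm is $O(M^2)$. Since $u-S_ju$ is orthogonal to $S_{j-1}v$, we get $|H_h-G|\le C2^{-2j\alpha}M^3$. Next, $\Xi$ is a sum of derivatives of~$\Psi$, each multiplied by at most three factors. At most one of the factors has the form $\p_h^k\cA\p_h^lG$, and it is $O(2^{j(1-\alpha)}M^3)$ by~\eqref{4.1}. The others are of the form $\p_h^kG$ or are Fourier coefficients of~$\p_h^kX$, and they are $O(M^3)$. Thus
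$$
|(H_h-G)\Xi|\le C2^{j(1-3\alpha)}M(z)^{12},
$$
where $C$ does not depend on~$j$. Integrating~\eqref{4.16} and letting $j\to\infty$, we prove the claim.

\smallskip
{\it Step 3: Identification.}
The space of those~$a$ for which $(0,a,0)\in\VV_0$ contains the functions~$\sigma_i$ and is stable under taking cubes. By polarisation, it is stable under triple products. Hence $\VV_0\supset\OO\times\OO\times\R^m$. The integral $(D_h\psi,\nu_t)$ is continuous in $h\in C^2\times C^2\times\R^m$, so (H) implies that $\VV_0=\VV$.

Write $z=z^{\le n}+z^{>n}$, where $z^{\le n}$ consists of~$r$ and of the Fourier modes with $|k|\le n$. We use the identities $(D_h\psi,\nu_t)=0$ with $h$ of degree at most~$n$ and with $\psi=\psi_1(z^{\le n})\psi_2(z^{>n})$. They show that almost every conditional law~$\lambda$ of~$z^{\le n}$ given~$z^{>n}$ satisfies $T\p_h\lambda+H_h\lambda=0$ in the sense of distributions. These equations determine~$\lambda$. Therefore, for $\psi\in\DD$ and large~$n$,
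$$
(\psi,\nu_t)=\int_\XX\frac{\int\psi(\tilde z)\,e^{-U(\tilde u^{\le n}+u^{>n})/T}\mu_0(d\tilde z)}{\int e^{-U(\tilde u^{\le n}+u^{>n})/T}\mu_0(d\tilde z)}\,\nu_t(dz).
$$
The Fourier series of a continuous function converges in~$L^4$, and $U$ is continuous and bounded below on~$L^4$. So the ratio tends to $(\psi,\mu)$ as $n\to\infty$, for every~$z$. It is bounded by $\sup|\psi|$, and we conclude that $\nu_t=\mu$. \qed

\subsection{Completion of the proof}
\label{s4.7}
{\it Existence and uniqueness.}
The measure~$\mu$ is regular, and it is stationary by Proposition~\ref{p5.2}. If $\nu$ is any regular stationary measure, then the constant family $\nu_t=\nu$ satisfies~\eqref{2.4}, by It\^o's formula and Proposition~\ref{p2.8}. Hence $\nu=\mu$ by Proposition~\ref{p2.5}.

\smallskip
{\it Mixing.}
By linearity and density, it suffices to show that $\nu_t:=\PPPP_t^*(G\mu)$ converges weakly to~$\mu$ when $G\in\DD$ is a probability density. We have $\nu_t\le(\sup G)\mu$. So the family~$\{\nu_t\}$ is tight, and the functions $t\mapsto(\psi,\nu_t)$ with $\psi\in\DD$ are Lipschitz continuous. Any sequence $t_n\to\infty$ thus has a subsequence along which $\nu_{t_n+t}$ converges weakly, for every $t\in\R$, to a measure $\nu_t^\infty\le(\sup G)\mu$. The limiting family is weakly continuous and satisfies the first relation in~\eqref{2.4}. It satisfies the second one in view of~\eqref{5.1}. Proposition~\ref{p2.5} gives $\nu_0^\infty=\mu$.

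\smallskip
{\it Time averages.}
Suppose that $\int|z|_\alpha^{16}\,\bar\nu_{t_n}(dz)$ is bounded for some $\alpha>1/3$ and some sequence $t_n\to\infty$. Then $\{\bar\nu_{t_n}\}$ is tight. Each of its limit points is stationary by the Feller property, and it integrates $|z|_\alpha^{16}$ because this function is lower semicontinuous. So each limit point equals~$\mu$, and the first assertion follows. For $\alpha=\frac12$ this contradicts the fact that $|z|_{1/2}=\infty$ almost surely under~$\mu$. This proves~\eqref{2.2} and completes the proof of Theorem~\ref{t2.1}. \qed

\section{Appendix}
\label{s5}
\subsection{Cauchy problem and Gibbs measure}
\label{s5.1}
The two results of this subsection are essentially known~\cite{RT}. We include the proofs because our phase space is different. By d'Alembert's formula, the free wave equation defines a strongly continuous group in~$\XX$, as it does in~$\EE$. The operator~$L$ in~\eqref{3.1} is a bounded perturbation of its generator in both spaces. Solutions of~\eqref{3.1} are understood in the sense of Duhamel's formula, in which the term containing~$\dot\omega$ is defined by integration by parts.

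\begin{proposition}\label{p5.1}
For any $\omega\in\Omega_t$, $s\in[0,t]$, and $z\in\XX$, Eq.~\eqref{3.1} has a unique solution in $C([0,t],\XX)$ that equals~$z$ at time~$s$. It depends continuously on~$(\omega,z)$, and it takes values in~$\EE$ if $z\in\EE$.
\end{proposition}

\begin{proof}
The map $z\mapsto(0,f(u),0)$ from~$\XX$ to~$\EE$ is Lipschitz continuous on bounded sets. This gives local existence, uniqueness, and continuous dependence in both directions of time. For an a priori bound we argue as in~\cite{BT}. Write the solution as $z_{\rm lin}+y$, where $z_{\rm lin}$ solves the same problem without the nonlinear term. Then $y=(v,\dot v,c)$ is continuous with values in~$\EE$, and
$$
\frac d{dt}H(y)=-|c|^2-\la f(v+u_{\rm lin})-f(v),\dot v\ra.
$$
Since $u_{\rm lin}$ is bounded and $f$ is cubic, we have $\|f(v+u_{\rm lin})-f(v)\|\le C(1+\|v\|_{L^4}^2)$. Hence $|\frac d{dt}H(y)|\le C(H(y)+C)$, and Gronwall's inequality excludes blow-up.
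\end{proof}

\begin{proposition}\label{p5.2}
The measure~$\mu$ is stationary. Moreover, for $G,\psi\in\DD$ and $i=1,\dots,m$,
\begin{equation}\label{5.1}
\int_0^\infty\bigl|(D_i\psi,\PPPP_t^*(G\mu))\bigr|^2dt\le\frac T2\,\sup|G|^2\,\sup|\psi|^2.
\end{equation}
\end{proposition}

\begin{proof}
Replace $f(u)$ by $S_jf(S_ju)$ in~\eqref{1.1}, and $U(u)$ by $U(S_ju)$ in~\eqref{2.1}. For large~$j$, the modes with $|k|>2^{j+1}$ perform free rotations that preserve their Gaussian law, and $G$ and~$\psi$ do not depend on them. The remaining variables form a finite-dimensional diffusion with a generator of the form~\eqref{2.3}. Its vector field~$X$ is divergence free and conserves the truncated energy. These two properties persist if we multiply~$X$ by a smooth compactly supported function of the energy, after which the drift has bounded derivatives of all orders.

For the resulting diffusion, the Fokker--Planck equation shows that the truncated Gibbs measure~$\mu^j$ is stationary. It also shows that $G\mu^j$ evolves into $G_t\mu^j$, where
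$$
\frac d{dt}(G_t^2,\mu^j)=-2T\,(|\nabla_rG_t|^2,\mu^j).
$$
Since $(G_tD_i\psi,\mu^j)=-T(\psi\,\p_{r_i}G_t,\mu^j)$, inequality~\eqref{5.1} holds for this diffusion.

We now remove the cut-off in energy and then let $j\to\infty$. The measures $\mu^j$ have uniformly bounded densities with respect to~$\mu_0$ and converge to~$\mu$ in total variation. The maps $u\mapsto S_jf(S_ju)$ are uniformly Lipschitz on bounded subsets of~$C(\T)$ and converge to~$f$ uniformly on compact subsets. So the truncated solutions converge in~$\XX$ for every $(\omega,z)$. Stationarity passes to the limit, and so does~\eqref{5.1}, by uniform integrability and Fatou's lemma.
\end{proof}

\subsection{Tangent fields and shifts of the noise}
\begin{proposition}\label{p5.3}
The fields tangent to a probability measure~$\nu$ on~$\XX$ form a closed vector space.
\end{proposition}

\begin{proof}
Closedness follows from dominated convergence and the inequality
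$$
|\CC_\e(Z_1)-\CC_\e(Z_2)|\le\int_\XX\min\{1,\|Z_1-Z_2\|_\EE\}\,d\nu.
$$
A field~$Z$ is tangent if and only if there are couplings $(z_\e,z_\e')$ of~$\nu$ with itself such that $\e^{-1}(z_\e'-z_\e)-Z(z_\e)\to0$ in probability in~$\EE$. In this case $z_\e'-z_\e\to0$ in probability. Since $\nu$ is tight, we then have $Z_1(z_\e')-Z_1(z_\e)\to0$ in probability for any field~$Z_1$. Exchanging $z_\e$ and~$z_\e'$, we see that $-Z$ is tangent. Rescaling~$\e$ shows that the positive multiples of~$Z$ are tangent. Finally, let $Z_1$ be another tangent field, with couplings $(z_\e',z_\e'')$. Gluing the two couplings along~$z_\e'$, we obtain pairs $(z_\e,z_\e'')$ which show that $Z+Z_1$ is tangent.
\end{proof}

\begin{proposition}\label{p5.4}
Let $\lambda$ be a finite measure on $\Omega_t\times\XX$ that is absolutely continuous with respect to $\IW\otimes\nu$, and let $\eta\in\Omega_t$ be a $C^1$ path. Then the image of~$\lambda$ under the map $(\omega,y)\mapsto(\omega+\e\eta,y)$ converges to~$\lambda$ in total variation as $\e\to0$.
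\end{proposition}

\begin{proof}
Let $G$ be the density of~$\lambda$. By the Cameron--Martin formula, the image has the density
$$
G(\omega-\e\eta,y)\exp\Bigl(\e\int_0^t\dot\eta\cdot d\omega-\frac{\e^2}2\int_0^t|\dot\eta|^2ds\Bigr).
$$
It converges to~$G$ in $L^1(\IW\otimes\nu)$ if $G$ is bounded and continuous. Such functions are dense in~$L^1$, and the shift is an isometry for the total variation norm. The general case follows.
\end{proof}

\subsection{Entropy of a process observed with a Gaussian error}
\begin{proposition}\label{p5.5}
Let $\theta_s=\theta_0+\int_0^sb_{s'}\,ds'+\Sigma\omega(s)$, $0\le s\le t$, be an It\^o process in~$\R^n$, where $\Sigma$ is a constant matrix and $\omega$ is a Brownian motion. Suppose that $\E|\theta_0|^4+\int_0^t\E|b_s|^4ds<\infty$. Let $\xi$ be an independent standard Gaussian vector, and set $Y_s=\theta_s+\e\xi$ and $\rho_s=\e^{-1}\E(\xi|Y_s)$. Then the entropy $\cS(Y_s)=-\int g_s\log g_s\,dy$ of the density~$g_s$ of~$Y_s$ satisfies
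$$
\cS(Y_t)-\cS(Y_0)=\int_0^t\E\Bigl(b_s\cdot\rho_s+\frac12|\Sigma^*\rho_s|^2\Bigr)\,ds.
$$
\end{proposition}

\begin{proof}
Let $\phi$ be the density of~$\e\xi$. Then $g_s(y)=\E\,\phi(y-\theta_s)$ and $\rho_s=-\nabla\log g_s(Y_s)$. Jensen's inequality gives $|\log g_s(y)|\le C(1+|y|^2)$, uniformly in~$s$. It also gives
$$
\exp\bigl(\tfrac12\e^2|\nabla\log g_s(y)|^2\bigr)\le\E\bigl(e^{|\xi|^2/2}\,\big|\,Y_s=y\bigr)=\frac{\phi(0)}{g_s(y)},
$$
whence $|\nabla\log g_s(y)|\le C(1+|y|)$. By It\^o's formula,
$$
\p_sg_s(y)=-\operatorname{div}\Bigl(\E\,b_s\phi(y-\theta_s)-\tfrac12\Sigma\Sigma^*\nabla g_s(y)\Bigr).
$$
The moment assumption implies that this function and the vector field under the divergence are integrable over $[0,t]\times\R^n$ with the weight $1+|y|^2$. We may therefore multiply the equation by $-(1+\log g_s)$ and integrate by parts. This gives the required identity.
\end{proof}

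\end{document}
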